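# A subquadratic threshold for the linear independence of polylogarithms and Lerch values

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $1,\mathrm{Li}_1(1/q),\dots,\mathrm{Li}_r(1/q)$ are linearly independent over $\mathbb Q$ whenever $r\ge100$ and the integer $q$ satisfies $\log |q|\ge 5r^{3/2}\sqrt{\log r}$. The known criteria require $\log|q|$ to be at least of order $r^2$. We obtain the same saving in the full setting of David, Hirata-Kohno and Kawashima: Lerch functions with distinct rational shifts, at several points of any number field, at any place. The proof also gives a linear independence measure.

## 1. Introduction

### Setting

For a rational $x\in[0,1)$ and an integer $s\ge1$, put
$$\Phi_s(x,z)=\sum_{l\ge1}\frac{z^l}{(l+x)^s},\qquad \mu(x)=\operatorname{den}(x)\prod_{p\mid \operatorname{den}(x)}p^{1/(p-1)} .$$
Thus $\Phi_s(0,z)=\mathrm{Li}_s(z)$.

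Let $K$ be a number field. For each place $v$, let $|\cdot|_v$ be the usual absolute value raised to the power $[K_v:\mathbb Q_v]/[K:\mathbb Q]$, and let $\|\cdot\|_v$ be the maximum norm. The height of a nonzero vector $\mathbf y$ is $h(\mathbf y)=\sum_v\log\|\mathbf y\|_v\ge0$.

Fix the following data:

- a place $v_0$ of $K$;
- distinct nonzero $z_1,\dots,z_m\in K$ with $\|\mathbf z\|_{v_0}<1$;
- distinct rationals $x_1,\dots,x_d\in[0,1)$, with least common denominator $b$;
- positive integers $r_1,\dots,r_d$.

Put $r=\max r_j$, $\rho=\sum r_j$ and $N=m\rho$. We study the $N+1$ elements of $K_{v_0}$
$$1,\qquad \Phi_s(x_j,z_i)\quad(1\le i\le m,\ 1\le j\le d,\ 1\le s\le r_j).\tag{1}$$
The criteria are expressed through
$$\ell=-\log\|\mathbf z\|_{v_0},\qquad \delta=h(1,\mathbf z)-\ell,\qquad \sigma=r\min\Big\{b,\ \sum_{j=1}^d\big(2+\log\mu(x_j)\big)\Big\}.$$
One has $\delta\ge h(\mathbf z)\ge0$. For example, let $K=\mathbb Q$, $v_0=\infty$ and $z_i=\alpha_i/q$ with fixed integers $\alpha_i$. Then $\ell=\log |q|+O(1)$, while $\delta$ and $h(\mathbf z)$ stay bounded as the integer $q$ varies.

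### Known results

David, Hirata-Kohno and Kawashima [DHK2, Theorem 2.1], extending [DHK1], proved that the numbers (1) are linearly independent over $K$ if
$$\ell>N\delta+Nr\max_j\operatorname{den}(x_j)+\sum_jr_j\log\mu(x_j)+N\log2+\rho\log\frac{(N+1)^{N+1}}{N^N}.\tag{2}$$
They write $z_i=\alpha_i/\beta$. The coefficient of $\log\|\boldsymbol\alpha\|_{v_0}$ is printed there as $N$. We use $N+1$, which is what their proof gives and which makes the condition depend only on $\mathbf z$.

The right side of (2) always exceeds $r^2$. The same quadratic growth occurs in the classical case of $1,\mathrm{Li}_1(1/q),\dots,\mathrm{Li}_r(1/q)$. There Nikishin [N] needs $\log|q|$ of order $r^2\log r$, and Hata's sharper result [H] needs $\log|q|\ge(1+o(1))r^2$.

Later work has gone in other directions:

- hypergeometric functions [DHK3] and multiple polylogarithms [K];
- partial dimension bounds [M];
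- sharper results for the dilogarithm [RV, P, TZ];
- explicit forms [O] of the general $G$-function theorems of Bombieri and André [A].

To my knowledge, no subquadratic threshold was known, even for the irrationality of the single number $\mathrm{Li}_r(1/q)$.

### New results

**Theorem 1.** *Let $L=\log(6\rho)$. The numbers (1) are linearly independent over $K$ if*
$$\ell>\big(3\sqrt{NL}+6d\big)(\delta+\sigma)+4\big(\sqrt{NL}+mL\big)\sigma+N\big(8+5h(\mathbf z)\big).$$

For fixed $m$ and fixed shifts, this lowers the constant term of (2) from order $r^2$ to $O(r^{3/2}\sqrt{\log r})$. It also lowers the coefficient of $\delta$ from order $r$ to $O(\sqrt{r\log r})$, at the price of the term in $h(\mathbf z)$. That term depends only on the ratios $z_i/z_1$ and vanishes when $m=1$. For small depths, or when $h(\mathbf z)$ is very large, the earlier criteria can still be the better ones.

**Corollary 2.** *Let $r\ge100$, and let $z\in K$ satisfy $0<|z|_{v_0}<1$ and*
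$$\ell\ge\sqrt{r\log r}\,\big(5r+\tfrac94\delta\big).$$
*Then $1,\mathrm{Li}_1(z),\dots,\mathrm{Li}_r(z)$ are linearly independent over $K$. In particular, this holds over $\mathbb Q$ for $z=1/q$ whenever $q$ is an integer with $\log|q|\ge5r^{3/2}\sqrt{\log r}$.*

The last bound is below $r^2$ for every $r\ge120$. For polylogarithms with periodic coefficients, there is also a square-root saving in the period.

**Corollary 3.** *Let $b,r,q$ be positive integers with $\log q\ge23\,r\sqrt{br\log(12br)}$. Then $1$ and the $br$ numbers*
$$\sum_{l\ge1,\ l\equiv c\ (\mathrm{mod}\ b)}\frac{1}{q^l\,l^s}\qquad(0\le c<b,\ 1\le s\le r)$$
*are linearly independent over $\mathbb Q$.*

In this situation (2) requires $\log q>br^2$.

### The method

The proof of (2) approximates all $N$ functions at once. It needs polynomials of degree $Nn$ to gain $n$ orders of vanishing, and the denominators grow exponentially with the degree.

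We approximate only the single function attached to a hypothetical relation. We make its coefficients polynomials in an extra variable $t$, so that the problem is stable under differentiation. In the polylogarithmic case, a multiplier of degree less than $A$ in $t$ gives $A$ unknowns per coefficient, against only $r+A-1$ equations. A degree of order $rn/A$ then suffices.

The approximants are no longer explicit, so we estimate a large determinant. The relation supplies a positive proportion of its rows. Its denominator is small because a large prime can affect only about $A$ rows in each block of $r+A-1$. Balancing the two costs gives $A\approx\sqrt{r/\log r}$.

Several ingredients have precedents. The variable $t$ is a one-parameter variant of Chudnovsky's graded Padé approximation ([C]; see [FR]). High-order derivatives at the point of evaluation were used for $G$-functions by Dèbes [D] and André [A]. The determinant is an interpolation determinant in the sense of Laurent [L]. The zero estimate is a Wronskian argument of Shidlovskii type, as in [BB]. The only non-elementary result we use without proof is the prime number theorem.

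## 2. The general criterion

A *profile* is a function $g:\mathbb Q\to\mathbb Z_{\ge0}$ of period $1$, supported on finitely many classes modulo $1$. Put $|g|=\sum_{0\le y<1}g(y)$, and let $b_g$ be the least common denominator of the support of $g$. For two profiles $g,f$, define
$$(g*f)(\kappa)=\max\{g(y)+f(\kappa-y)-1:\ g(y)>0,\ f(\kappa-y)>0\},$$
with $\max\emptyset=0$. This operation is monotone in both arguments, and $|g*f|\ge|g|$ if $f\neq0$. Let $\mathbf r$ be the profile equal to $r_j$ on $x_j+\mathbb Z$ and to $0$ elsewhere.

For $\mathbf a=(a_0,(a_{ijs}))\in K^{N+1}$, write
$$\Lambda=\Lambda(\mathbf a)=a_0+\sum_{i,j,s}a_{ijs}\Phi_s(x_j,z_i).$$

**Theorem 4.** *Let $g$ be a nonzero profile, $A=|g|$, $B\ge|g*\mathbf r|$ and $\tau>0$. Put $U=(B+\tau)/A$, $D=U+m\tau$, and*
$$\begin{aligned}V=\ell&-D(\delta+\sigma)-\frac{\sigma A(D+1)(1+\log U)}{\tau}-B\Big(m+\frac{U+1}{2\tau}\Big)h(\mathbf z)\\&-\frac\tau2\big(1+\log(Ab_g^2)\big)-\big(m(B+\tau)+D\big)\log2 .\end{aligned}$$
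*If $V>0$, the numbers (1) are linearly independent over $K$. Moreover, for every $\varepsilon>0$ and every nonzero $\mathbf a$ of sufficiently large height,*
$$|\Lambda(\mathbf a)|_{v_0}\ge\|\mathbf a\|_{v_0}\,e^{-(\vartheta+\varepsilon)h(\mathbf a)},\qquad \vartheta=\frac{(B+\tau)(D+1)\ell}{\tau V}.$$

Theorem 4 is proved in Sections 3–6. We first deduce the results of the introduction.

Take $\tau=B/(mA)$. Then $U\le2B/A$, $D\le3B/A$ and $D+1\le4B/A$. Using $1+\log A\le A$ and $\frac12+5\log2<4$, we find that $V>0$ whenever
$$\ell>\frac{3B}{A}(\delta+\sigma)+4mA\sigma\log\frac{6B}A+mB\Big(4+\frac52h(\mathbf z)\Big)+\frac BA\log b_g.\tag{3}$$

*Proof of Theorem 1.* Let $g$ equal $A$ on $\mathbb Z$ and $0$ elsewhere, where
$$A=\min\Big\{\big\lceil\sqrt{\rho/(mL)}\,\big\rceil,\ \lceil\rho/d\rceil\Big\}.$$
Then $b_g=1$, and we may take $B=\rho+d(A-1)\le2\rho$. We have
$$B/A\le\rho,\qquad B/A\le\rho/A+d\le\sqrt{NL}+2d,\qquad mAL\le\sqrt{NL}+mL.$$
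So the hypothesis implies (3). ∎

*Proof of Corollary 2.* Here $m=d=1$, $\sigma=r$ and $h(\mathbf z)=0$. Apply Theorem 4 with $g$ supported on $\mathbb Z$ and
$$\tau=\sqrt{r\log r},\qquad A=\lceil r/\tau\rceil,\qquad B=r+A-1.$$
For $r\ge100$ we have $\tau>21.4$ and $5\le A\le1.215\,r/\tau$. Hence
$$U\le\tau+1+\tau/5\le1.25\,\tau,\qquad D\le2.25\,\tau,\qquad D+1\le2.3\,\tau,\qquad1+\log U\le0.94\log r.$$
The term of $V$ containing $\log U$ is therefore at most $2.63\,r\tau$ in absolute value. The last two terms together are at most $2.1\,r\le0.1\,r\tau$ in absolute value. Thus $V\ge\ell-2.25\,\tau\delta-4.98\,r\tau>0$. ∎

*Proof of Corollary 3.* The sum indexed by $(c,s)$ differs from $q^{-c}b^{-s}\Phi_s(c/b,q^{-b})$ by a rational number. So we take $m=1$, $z_1=q^{-b}$, and all shifts $c/b$ with depth $r$. Then $N=br$, $\sigma\le N$, $\ell=b\log q$ and $\delta=h(\mathbf z)=0$.

Put $L'=\log(12N)$ and $A=\lceil\sqrt{N/L'}\,\rceil\le N$. Choose any profile $g\le\mathbf r$ with $|g|=A$. We may take $B=2N$, so that $B/A\le2\sqrt{NL'}$. Since $\log b_g\le N/2$, the right side of (3) is at most
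$$N\big(11\sqrt{NL'}+4L'+8\big)<23N\sqrt{NL'}\le\ell.\qquad∎$$

## 3. Two families of linear forms

Fix $\mathbf a\ne0$. We may assume that some $a_{ijs}$ is nonzero, since otherwise $\Lambda\neq0$ and $h(\mathbf a)=0$.

### The series attached to $\mathbf a$

For $x\in x_j+\mathbb Z$, put
$$w_{i,x}(t)=\sum_{s=1}^{r_j}a_{ijs}\frac{(-t)^{s-1}}{(s-1)!},$$
and put $w_{i,x}=0$ for all other $x\in\mathbb Q$. For rational $\lambda>0$, define
$$w_\lambda=\sum_{i=1}^mz_i^{\lfloor\lambda\rfloor}w_{i,\lambda},\qquad c_\lambda=\sum_{s\ge1}\frac{(-\partial_t)^{s-1}w_\lambda}{\lambda^{s}},\qquad F(X,t)=\sum_{\lambda>0}c_\lambda(t)X^\lambda .$$
Then $(\lambda+\partial_t)c_\lambda=w_\lambda$. For $\lambda\in x_j+\mathbb Z$ we have $c_\lambda(0)=\sum_{i,s}a_{ijs}z_i^{\lfloor\lambda\rfloor}\lambda^{-s}$. Hence, in $K_{v_0}$,
$$\sum_{\lambda>0}c_\lambda(0)=\omega+\Lambda,\qquad\text{where}\quad\omega=-a_0+\sum_{i,j,s:\ x_j>0}a_{ijs}x_j^{-s}\in K.\tag{4}$$

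### A reduction

Define $\mathbf r'(x)=1+\max_i\deg w_{i,x}$, with $\deg0=-1$. This is a nonzero profile, and $\mathbf r'\le\mathbf r$. Among the nonzero profiles $g'\le g$, choose one that minimizes $(|g'*\mathbf r'|+\tau)/|g'|$.

Replace $(\mathbf r,g,B)$ by $(\mathbf r',g',|g'*\mathbf r'|)$, keeping $r,\sigma,\tau$ and the lists of points and shifts unchanged. None of $A,B,U,D,b_g$ increases. So $V$ does not decrease and $\vartheta$ does not increase. We may therefore assume that
$$\mathbf r(x)=1+\max_i\deg w_{i,x},\qquad B=|g*\mathbf r|,\tag{5}$$
$$|g'*\mathbf r|+\tau\ge U|g'|\quad\text{for every nonzero profile }g'\le g.\tag{6}$$
Only finitely many pairs $(\mathbf r,g)$ arise in this way. All constants and error terms below are therefore independent of $\mathbf a$.

### The auxiliary space

Let $n$ be a large integer. Put
$$T=\lceil\tau n\rceil,\qquad k=\lfloor Un\rfloor-(m+1)(A+B)-1,\qquad M=k+mT=Dn+O(1),$$
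and $\Delta(X)=\prod_{i=1}^m(1-z_iX)$. Let $\mathcal V$ be the $K$-vector space with basis
$$\Delta(X)^TX^ut^s\qquad(u\in\mathbb Q,\ 0\le u<k,\ \ s\in\mathbb Z,\ 0\le s<g(u)).\tag{7}$$
Its dimension is $Ak=Bn+T-O(1)$.

We write elements of $\mathcal V$ in two ways:
$$Q=\sum_{0\le\eta<M}q_\eta(t)X^\eta=\sum_{0\le y<1}X^yQ_y(X,t).$$
Here $\deg q_\eta<g(\eta)$, and each $Q_y\in K[X,t]$ is divisible by $\Delta^T$.

For rational $\kappa\ge M$, the coefficient of $X^\kappa$ in $QF$ is
$$R_\kappa(Q)=\sum_\eta q_\eta\, c_{\kappa-\eta}.$$
It is a polynomial in $t$ of degree less than $(g*\mathbf r)(\kappa)$. The coefficients of the $R_\kappa$ with $M\le\kappa<M+n$ give $Bn$ linear forms on $\mathcal V$. We call them the *Padé forms*.

The second family comes from (4). Put
$$\gamma_\eta=\omega-\sum_{0<\lambda<M-\eta}c_\lambda(0),\qquad S(Q)=\sum_\eta\gamma_\eta\, q_\eta(t)e^{\eta t}\in K[[t]].$$
For $0\le l<T$, let $S_l(Q)$ be the coefficient of $Y^l$ in $S(Q)$ after the substitution $t=\log(1+Y)$. All the $S_l(Q)$ vanish if and only if $S(Q)\equiv0\pmod{t^T}$.

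The next lemma links the two families.

**Lemma 5.** *For $Q\in\mathcal V$ and $\kappa\ge M$,*
$$e^{\kappa t}R_\kappa(Q)\equiv\sum_\eta c_{\kappa-\eta}(0)\,q_\eta(t)e^{\eta t}\pmod{t^T}.$$

*Proof.* We have $e^{\lambda t}c_\lambda(t)=c_\lambda(0)+\int_0^te^{\lambda \xi}w_\lambda(\xi)\,d\xi$. So the difference of the two sides is
$$\sum_{y,i}z_i^{\lfloor\kappa-y\rfloor}\int_0^te^{\kappa\xi+y(t-\xi)}\,w_{i,\kappa-y}(\xi)\,Q_y\big(e^{t-\xi}/z_i,\ t\big)\,d\xi .$$
Since $(1-z_iX)^T$ divides $Q_y$, each integrand is divisible by $(t-\xi)^T$ in $K[[t,\xi]]$. ∎

## 4. The zero estimate

**Lemma 6.** *The Padé forms and $S_0,\dots,S_{T-1}$ span the dual of $\mathcal V$.*

*Proof.* Suppose they all vanish at some $Q\neq0$. Let $g'\le g$ be the profile with $g'(y)=1+\deg_tQ_y$ for $0\le y<1$. Put
$$f=g'*\mathbf r,\qquad A'=|g'|,\qquad B'=|f|,\qquad J=A'+B'\le A+B.$$
We construct a nonzero Wronskian and show that it has too many zeros.

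**Step 1: derivatives.** Let $P$ be the part of $QF$ with exponents less than $M$. Then $QF-P=O(X^{M+n})$. Put $\nabla=X\partial_X+\partial_t$, and define
$$Q^{(l)}=\nabla^lQ,\qquad P^{(0)}=P,\qquad P^{(l+1)}=\nabla P^{(l)}-Q^{(l)}\nabla F.$$
By induction,
$$Q^{(l)}F-P^{(l)}=\nabla^l(QF-P)=O(X^{M+n}).\tag{8}$$

The series $\nabla F=\sum_\lambda w_\lambda X^\lambda$ is the sum over $i,j$ of the terms
$$w_{i,x_j}(t)\frac{X^{x_j}}{1-z_iX}\quad(x_j>0),\qquad w_{i,0}(t)\frac{z_iX}{1-z_iX}\quad(x_j=0).$$
For $l<T$, the element $Q^{(l)}$ is divisible by $\Delta^{T-l}$. So $Q^{(l)}\nabla F$ is a finite sum with exponents in $[0,M)$. The same then holds for $P^{(l)}$ when $l\le T$. By (8), $P^{(l)}$ is the part of $Q^{(l)}F$ with exponents less than $M$.

Evaluate at $t=0$ and $X=1$, sending every power $X^\eta$ to $1$. We get
$$\omega\, Q^{(l)}(1,0)-P^{(l)}(1,0)=\frac{d^l}{dt^l}S(Q)\Big|_{t=0}=0\qquad(0\le l<T).\tag{9}$$

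Now split $Q^{(l)}$ and $P^{(l)}$ according to the power of $t$ and the class $y$ modulo $1$ of the exponent of $X$. This gives $A'$ components of $Q^{(l)}$ and $B'$ components of $P^{(l)}$, each lying in some $X^yK[X]$. They form a row vector $\mathbf v_l$ of length $J$. Put
$$W=\det(\mathbf v_0,\dots,\mathbf v_{J-1}).$$

**Step 2: $W\ne0$.** Embed $K$ in $\mathbb C$. For $\kappa\in[0,1)$ with $f(\kappa)>0$, let $G_\kappa$ be the part of $QF-P$ with exponents in $\kappa+\mathbb Z$. For large integers $l$, its coefficient of $t^{f(\kappa)-1}X^{\kappa+l}$ equals
$$\sum_{i=1}^mz_i^l\varphi_i(l),\qquad\varphi_i(l)=\sum_\eta\frac{z_i^{\lfloor\kappa-\eta\rfloor}\,[t^{f(\kappa)-1}]\big(q_\eta w_{i,\kappa-\eta}\big)}{\kappa+l-\eta}.$$
By (5) and the definition of $g'$, some numerator is nonzero. Distinct $\eta$ give distinct poles. So some $\varphi_i$ is a rational function that is not a polynomial.

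The Taylor coefficients of a rational function are eventually of the form $\sum_\zeta\zeta^lp_\zeta(l)$ with polynomials $p_\zeta$. The sequences $(\zeta^l)_l$, for distinct $\zeta\in\mathbb C^\times$, are linearly independent over $\mathbb C(l)$. Hence $G_\kappa$ has degree exactly $f(\kappa)-1$ in $t$, and its leading coefficient does not lie in $X^\kappa\mathbb C(X)$.

It follows, class by class, that the leading $t$-coefficients of the nonzero $X^yQ_y$ and of the $G_\kappa$ are linearly independent over $\mathbb C$. By looking at the highest power of $t$ in a relation, we see that the $J$ series
$$\partial_t^s(X^yQ_y)\quad(0\le s<g'(y)),\qquad\partial_t^sG_\kappa\quad(0\le s<f(\kappa))\tag{10}$$
are linearly independent over $\mathbb C$.

Suppose $W=0$. Then $\sum_{l<J}p_l(X)\mathbf v_l=0$ for some polynomials $p_l$, not all zero. By (8), the operator $\sum_l p_l\nabla^l$ kills both $Q$ and $QF-P$. It commutes with $\partial_t$ and preserves classes of exponents, so it kills all the series (10).

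These series converge for small $X$. Substituting $t=\log X$ preserves their linear independence and turns $\nabla$ into $X\,d/dX$. We obtain $J$ independent solutions of a nonzero linear differential equation of order less than $J$, which is impossible.

**Step 3: counting zeros.** All exponents in $W$ are at most $JM$. By subtracting combinations of the $A'$ columns coming from $Q^{(l)}$, we can replace the other $B'$ columns by the components of $P^{(l)}-Q^{(l)}F$. By (8), all exponents in $W$ are then at least $B'(M+n)$. Thus $W$ is a rational power of $X$ times a nonzero polynomial $W_0$ with
$$\deg W_0\le A'M-B'n.$$
The columns coming from $Q^{(l)}$ show that $\Delta^{A'(T-J)}$ divides $W_0$.

Next consider $X=1$, which is not a zero of $\Delta$. Put $\theta=X\,d/dX$. The recurrences in Step 1 read $\mathbf v_{l+1}=\theta\mathbf v_l+\mathbf v_l\Omega$, where the matrix $\Omega$ is independent of $l$ and has zero diagonal. Hence
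$$\theta\det(\mathbf v_{l_1},\dots,\mathbf v_{l_J})=\sum_{i=1}^J\det(\mathbf v_{l_1},\dots,\mathbf v_{l_i+1},\dots,\mathbf v_{l_J}).$$
So for $s\le T-J$, the function $\theta^sW$ is a sum of determinants of vectors $\mathbf v_l$ with $l<T$. By (9), the values of these vectors at $X=1$ lie in one hyperplane. Therefore $(X-1)^{T-J}$ divides $W_0$.

We conclude that $(mA'+1)(T-J)\le A'M-B'n$. Since $M=k+mT$, this gives
$$B'n+T\le A'k+(mA'+1)J.$$
By (6), the left side is at least $A'Un$. Thus $Un\le k+(m+1)(A+B)$, contrary to the choice of $k$. ∎

## 5. A count of prime powers

Let $\nu(\lambda)$ be the numerator of a positive rational $\lambda$ in lowest terms. For an integer $H\geq1$ and a prime power $p^f$, let $\mathcal N_H(p^f)$ be the number of
$$\lambda\in(0,H)\cap\bigcup_j(x_j+\mathbb Z)\qquad\text{with}\qquad p^f\mid\nu(\lambda).$$
For real $u\ge1$, put
$$\psi_p(u,H)=\sum_{f\ge1}\min\{u,\mathcal N_H(p^f)\}.$$
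In particular, $\psi_p(1,H)$ is the largest $p$-adic valuation of these numerators.

**Lemma 7.** *For fixed $u\ge1$ and $H\to\infty$,*
$$r\sum_p\psi_p(u,H)\log p\le\sigma(1+\log u)H+o(H).$$

*Proof.* We use the prime number theorem in the forms
$$\sum_{p^f\le X}\log p=X+o(X),\qquad\sum_{p^f\le X}\frac{\log p}{p^f}=\log X-\gamma+o(1),$$
where $\gamma$ is Euler's constant. Write $\Sigma=\sum_p\psi_p(u,H)\log p$. We prove one bound for each term of the minimum defining $\sigma$.

The numbers $b\lambda$ are distinct positive integers less than $bH$, and $\nu(\lambda)$ divides $b\lambda$. Hence $\mathcal N_H(p^f)\le\lfloor bH/p^f\rfloor$. Splitting the sum at $p^f=bH/u$ gives
$$\Sigma\le b(1+\log u)H+o(H).$$

For the second bound, note that $\min\{u,\cdot\}$ is subadditive. So it suffices to treat a single shift $x$, with denominator $b_x$. The numerators then form an arithmetic progression with difference $b_x$, and
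$$\sum_{p,f}\mathcal N_H(p^f)\log p=\sum_\lambda\log\nu(\lambda)=H\log(b_xH)-H+o(H).$$
If $p\nmid b_x$, then $\mathcal N_H(p^f)\ge H/p^f-1$. Replacing $\mathcal N_H(p^f)$ by its minimum with $u$ therefore lowers it by at least $H/p^f-1-u$. Using this for $p^f\le H/u$ gives
$$\Sigma\le H\big(\log\mu(x)+\log u+\gamma+1/u\big)+o(H)\le\big(2+\log\mu(x)\big)(1+\log u)H+o(H).\qquad∎$$

## 6. The determinant: proof of Theorem 4

Choose a basis of the span of the Padé forms from among those forms. By Lemma 6, we can complete it with some of the $S_l$ to a basis of the dual of $\mathcal V$. Evaluate these forms, as rows, on the basis (7), as columns. The determinant $\mathcal D$ of this matrix is a nonzero element of $K$.

Since $Ak=Bn+T-O(1)$, there are $Bn-O(1)$ Padé rows and $T'=T-O(1)$ rows $S_l$. Each Padé row has an index $\kappa$, and each column has an index $u$. Put
$$E=\sum_{\text{Padé rows}}\kappa-\sum_{\text{columns}}u.$$
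Since $AU\ge B$,
$$E=\Big(B\big(D+\tfrac12\big)-\tfrac12AU^2\Big)n^2+O(n)\le B\Big(m\tau+\frac{U+1}2\Big)n^2+O(n).\tag{11}$$
For each place $v$, set
$$Z_v=\|\mathbf z\|_v,\qquad \Gamma_v=\|\mathbf a\|_v^{Ak}\,Z_v^{E}\,\max(1,Z_v)^{MT'}.$$
Below, $C_v\geq1$ denotes a constant independent of $n$ and $\mathbf a$, equal to $1$ for all but finitely many $v$.

### The entries

Write a column as
$$Q=\Delta^TX^ut^s=\sum_\eta\pi_\eta X^\eta t^s.$$
Each nonzero $\pi_\eta$ is a homogeneous polynomial of degree $\eta-u$ in $\mathbf z$ with integer coefficients. The absolute values of the coefficients of all the $\pi_\eta$ sum to $2^{mT}$. We have
$$S_l(Q)=\sum_\eta\gamma_\eta\pi_\eta\,\beta_l(\eta,s),\qquad\beta_l(\eta,s)=[Y^l]\,(1+Y)^\eta\log^s(1+Y).\tag{12}$$
Cauchy's inequality on the circle $|Y|=1-1/n$ gives $|\beta_l(\eta,s)|\le n^{O(1)}2^M$ for $l<T$.

Next, $\beta_l(\eta,s)$ is a sum of terms $\pm\binom\eta{l_0}/(l_1\cdots l_s)$ with $l_0+\dots+l_s=l$. The $f$-th largest of $l_1,\dots,l_s$ is at most $l/f$. Also $s<A$ and $b_g^{2l_0}\binom\eta{l_0}\in\mathbb Z$. So
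$$\varpi_l=b_g^{2l}\prod_{f=1}^A\operatorname{lcm}(1,\dots,\lfloor l/f\rfloor)$$
is a common denominator for the $\beta_l(\eta,s)$. By the prime number theorem,
$$\sum_{l<T}\log\varpi_l\le\frac{\tau^2}2\big(1+\log(Ab_g^2)\big)n^2+o(n^2).\tag{13}$$

### Finite places

Let $v\mid p$. Then $|\pi_\eta|_v\le Z_v^{\eta-u}$, and every coefficient of $c_\lambda$ has absolute value at most
$$C_v\|\mathbf a\|_vZ_v^\lambda\,|\nu(\lambda)|_v^{-r}.\tag{14}$$
By (12), it follows that
$$|S_l(Q)|_v\le C_v\|\mathbf a\|_v\max(1,Z_v)^MZ_v^{-u}\,|p|_v^{-r\psi_p(1,M)}\,|\varpi_l|_v^{-1}.\tag{15}$$

For the Padé rows we estimate minors, because a bound entry by entry would lose the saving. First evaluate these rows on the monomials $X^\eta t^s$ with $0\le\eta<M$ and $0\le s<g(\eta)$. The entry in a row of index $\kappa$ is a coefficient of $t^sc_{\kappa-\eta}$.

Consider one nonzero term in the expansion of a minor of this matrix, and fix a prime power $p^f$. We count the factors of this term for which $p^f\mid\nu(\kappa-\eta)$.

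- Each row is used at most once, so there are at most $Bn\le AUn$ such factors.
- For a given $\lambda$, at most $An$ monomials $X^\eta t^s$ satisfy $M\le\eta+\lambda<M+n$. Each monomial is used at most once, so there are at most $An\,\mathcal N_{M+n}(p^f)$ such factors.

Summing over $f$, we see that the product of the $\nu(\kappa-\eta)$ in this term has $p$-adic valuation at most $An\,\psi_p(U,M+n)$.

Now pass to the columns (7) by the Cauchy–Binet formula. By (14), a minor of order $I$ in the Padé rows has absolute value at most
$$(C_v\|\mathbf a\|_v)^I\,Z_v^{\sum\kappa-\sum u}\,|p|_v^{-rAn\psi_p(U,M+n)},$$
where the sums run over its rows and columns. Laplace expansion along the Padé rows, together with (15), gives
$$|\mathcal D|_v\le C_v^{Ak}\,\Gamma_v\,|p|_v^{-rAn\psi_p(U,M+n)-rT\psi_p(1,M)}\prod_{l<T}|\varpi_l|_v^{-1}.\tag{16}$$

### Infinite places

Here the coefficients of $c_\lambda$ have absolute value at most $C_v\|\mathbf a\|_vZ_v^\lambda$. So the entries in a Padé row and in a row $S_l$ are bounded respectively by
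$$C_v\|\mathbf a\|_v\,|2|_v^{mT}Z_v^{\kappa-u}\qquad\text{and}\qquad n^{O(1)}\|\mathbf a\|_v\,|2|_v^{mT+M}\max(1,Z_v)^MZ_v^{-u}.$$
Expanding the determinant gives
$$|\mathcal D|_v\le e^{O(n\log n)}\,\Gamma_v\,|2|_v^{AkmT+TM}.\tag{17}$$

### The gain at $v_0$

Assume now that
$$|\Lambda|_{v_0}\le\|\mathbf a\|_{v_0}Z_{v_0}^{M+n}.\tag{18}$$
Put
$$\gamma_\eta'=\gamma_\eta-\sum_{M\le\kappa<M+n}c_{\kappa-\eta}(0).$$
By Lemma 5, replacing $\gamma_\eta$ by $\gamma_\eta'$ in (12) changes $S_l$ by a linear combination of Padé forms. The chosen Padé rows span all the Padé forms. So this replacement leaves $\mathcal D$ unchanged.

By (4),
$$\gamma'_\eta=\sum_{\lambda\ge M+n-\eta}c_\lambda(0)-\Lambda .$$
We have $Z_{v_0}<1$, and $|\nu(\lambda)|_{v_0}^{-1}\le b\lambda$ if $v_0$ is finite. Together with (18), this gives
$$|\gamma_\eta'|_{v_0}\le n^{O(1)}\|\mathbf a\|_{v_0}Z_{v_0}^{M+n-\eta}.$$
Thus, in the bound for each modified row $S_l$, the factor $\max(1,Z_{v_0})^M=1$ can be replaced by $n^{O(1)}Z_{v_0}^{M+n}$. The right side of (16) or (17) at $v_0$ may therefore be multiplied by
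$$\exp\big(-\ell(M+n)T'+O(n\log n)\big).$$

### Conclusion

Take logarithms and sum over all places. We have
$$\sum_v\log\Gamma_v=Ak\,h(\mathbf a)+E\,h(\mathbf z)+MT'(\ell+\delta).$$
By the product formula and Lemma 7,
$$\begin{aligned}0\le{}&Ak\,h(\mathbf a)+E\,h(\mathbf z)+T'(M\delta-n\ell)+\sigma An(M+n)(1+\log U)+\sigma TM\\&+\sum_{l<T}\log\varpi_l+(AkmT+TM)\log2+o(n^2).\end{aligned}$$
Insert (11) and (13), and use $Ak\le(B+\tau)n$, $M=Dn+O(1)$ and $T,T'=\tau n+O(1)$. We have shown that (18) implies
$$\big(\tau V-o(1)\big)\,n\le(B+\tau)\,h(\mathbf a),\tag{19}$$
where $o(1)\to0$ as $n\to\infty$, uniformly in $\mathbf a$.

If $\Lambda=0$, then (18) holds for every $n$, and (19) contradicts $V>0$ for large $n$. This proves the linear independence.

For the measure, fix $\varepsilon'>0$ and take
$$n=\Big\lceil(1+\varepsilon')\frac{(B+\tau)h(\mathbf a)}{\tau V}\Big\rceil .$$
If $h(\mathbf a)$ is large, then (19) fails, and so (18) fails. Hence
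$$|\Lambda|_{v_0}>\|\mathbf a\|_{v_0}e^{-\ell(M+n)},\qquad \ell(M+n)=(1+\varepsilon')\,\vartheta\, h(\mathbf a)+O(1).$$
Taking $\varepsilon'$ small enough completes the proof of Theorem 4. ∎

## References

[A] Y. André, *G-functions and Geometry*, Vieweg, 1989.

[BB] D. Bertrand and F. Beukers, Équations différentielles linéaires et majorations de multiplicités, *Ann. Sci. École Norm. Sup.* 18 (1985).

[C] G. V. Chudnovsky, On some applications of diophantine approximations, *Proc. Nat. Acad. Sci. USA* 81 (1984).

[D] P. Dèbes, G-fonctions et théorème d'irréductibilité de Hilbert, *Acta Arith.* 47 (1986).

[DHK1] S. David, N. Hirata-Kohno and M. Kawashima, Linear forms in polylogarithms, arXiv:2010.09167.

[DHK2] S. David, N. Hirata-Kohno and M. Kawashima, Linear independence criteria for generalized polylogarithms with distinct shifts, arXiv preprint, February 2022.

[DHK3] S. David, N. Hirata-Kohno and M. Kawashima, Linear independence of values of hypergeometric functions and arithmetic Gevrey series, arXiv:2511.06534.

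[FR] S. Fischler and T. Rivoal, Rational approximations to values of E-functions, arXiv:2312.12043.

[H] M. Hata, On the linear independence of the values of polylogarithmic functions, *J. Math. Pures Appl.* 69 (1990).

[K] M. Kawashima, Linear independence of periods related to polylogarithms, arXiv:2605.17756.

[L] M. Laurent, Sur quelques résultats récents de transcendance, *Astérisque* 198–200 (1991).

[M] R. Marcovecchio, Vectors of type II Hermite–Padé approximations and a new linear independence criterion, arXiv:2006.11260.

[N] E. M. Nikishin, On irrationality of the values of the functions $F(x,s)$, *Mat. Sbornik* 109 (1979).

[O] M. Orr, Explicit height bounds for G-functions and unlikely intersections with lines in tori, arXiv:2607.09565.

[P] T. Prellberg, Three irrationality results for the dilogarithm, arXiv:2609.06895.

[RV] G. Rhin and C. Viola, The permutation group method for the dilogarithm, *Ann. Sc. Norm. Super. Pisa* (5) 4 (2005).

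[TZ] H. Tan and Y. Zhang, Uniform cubic bounds for irrational values of the dilogarithm, arXiv:2611.01066.
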